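\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\bq{\mathbf{q}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The $(\log t)^{2/3}$ law for a Matheron--de Marsily walk]{The $(\log t)^{2/3}$ law and renewal theorems for a three-dimensional Matheron--de Marsily walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Random walk in random scenery; randomly oriented lattice; superdiffusion; renewal theory; invariance principle}

\begin{document}

\begin{abstract}
Give independent random orientations to the lines of $\ZZ^3$ parallel to the first two axes, leave the third direction free, and let $(Z_t)_{t\ge0}$ be the simple random walk on this graph. Each of the first two coordinates of $Z$ sums a random scenery along a path which depends on that scenery. Ledger, T\'oth and Valk\'o predicted that $\EE[|Z_t|^2]$ is of order $t(\log t)^{2/3}$. We prove that $\EE[|Z_t|^2]\sim 2t\,(\frac3{2\pi}\log t)^{2/3}$. We also prove an invariance principle, in probability with respect to the orientations, and two renewal theorems. The main step is to identify the singularity of the Fourier transform of the renewal measure of $Z$.
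\end{abstract}
\maketitle

\section{Introduction}

The renewal measure of a process $(Z_t)_{t\ge0}$ on $\ZZ^d$ gives to each site the mean time spent there. After discounting at a rate $\lambda>0$, its Fourier transform is
$$\psi_\lambda(k):=\int_0^\infty e^{-\lambda t}\,\EE[e^{ik\cdot Z_t}]\,dt.$$
The behaviour of this function near $(\lambda,k)=(0,0)$ governs both the spreading of $Z$ and its potential theory. For a centred random walk with finite variance, $1/\psi_\lambda(k)$ is equivalent to $\lambda$ plus a quadratic form in $k$. The resulting Green functions and potential kernels are classical (see \cite{Spi}).

Other singularities appear for random walks in random scenery. These are the sums $\sum_y\xi_yN_n(y)$, where $N_n$ is the local time of a random walk and $\xi$ is an independent i.i.d.\ field. Their scaling limits go back to Kesten and Spitzer \cite{KS} and, for planar walks, to Bolthausen \cite{Bol}. In \cite{GP}, Guillotin-Plantard and P\`ene obtained renewal theorems for them. They first average over the scenery, which expresses the characteristic function through a self-intersection functional of the walk. They replace this functional by its asymptotic equivalent, sum over time to find the singularity of $\psi$, and invert the Fourier transform. Following them, we deduce renewal theorems from the singularity of $\psi$, for a model in which the path is not independent of the scenery.

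The model is the following. For $j\in\{1,2\}$, let $\cL_j$ be the set of lines of $\ZZ^3$ parallel to $e_j$, and set $\cL:=\cL_1\cup\cL_2$. We write $\ell_j$ for the line of $\cL_j$ through the origin. Let $(\xi_\ell)_{\ell\in\cL}$ be independent and uniform on $\{-1,1\}$. Given $\xi$, the walk $Z=(Z^1,Z^2,Z^3)$ starts from $0$ and jumps from $z$
\begin{itemize}
\item to $z+\xi_{\ell_j+z}\,e_j$ at rate $1$, for $j=1,2$;
\item to each of $z+e_3$ and $z-e_3$ at rate $1/2$.
\end{itemize}
We denote by $E^\xi$ the expectation given $\xi$, and by $\PP$ and $\EE$ the annealed probability and expectation. If $N_t(\ell)$ is the number of steps made along $\ell$ before time $t$, then
\begin{equation}\label{rwrs}
Z^j_t=\sum_{\ell\in\cL_j}\xi_\ell\,N_t(\ell),\qquad j=1,2.
\end{equation}
Thus $Z^1$ reads its scenery along $(Z^2,Z^3)$, while $Z^2$ reads its own along $(Z^1,Z^3)$.

When only one direction is oriented there is no such feedback. This is the model of Matheron and de Marsily \cite{MdM}, studied in the plane by Campanino and Petritis \cite{CP} and by Guillotin-Plantard and Le Ny \cite{GL}. When all directions are oriented, one obtains the randomly oriented Manhattan lattice.

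\noindent In \cite{LTV}, Ledger, T\'oth and Valk\'o observed that the walk defined above is the only model between these two that is not diffusive. They proved that, for small $\lambda$,
\begin{equation}\label{ltv}
C^{-1}|\log\lambda|^{1/2}\le\lambda^2\int_0^\infty e^{-\lambda t}\,\EE[|Z_t|^2]\,dt\le C|\log\lambda|,
\end{equation}
and they predicted that $\EE[|Z_t|^2]\asymp t(\log t)^{2/3}$. To our knowledge, \eqref{ltv} has not been improved since.

\noindent In \cite{Ng}, Nguyen considered the three-dimensional Manhattan lattice, where the predicted exponent is $1/2$. He confirmed it for the Laplace transform, up to powers of $\log|\log\lambda|$. For a diffusion in the curl of the planar Gaussian free field, sharp results with exponent $1/2$ were obtained in \cite{CMOW,ABK}.

\noindent In \cite{Yau}, Yau established the exponent $2/3$ for the planar asymmetric exclusion process, up to diverging corrections. Exact asymptotics and Gaussian limits were then proved by Cannizzaro, Moulard and Toninelli \cite{CMT} for the stochastic Burgers equation, and by Moulard \cite{Mou} for the exclusion process.

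\smallskip
For $t>1$ and $T>1$, we set
$$D(t):=\Big(\frac3{2\pi}\log t\Big)^{2/3},\qquad
\Lambda_Tz:=\Big(\frac{z_1}{\sqrt{TD(T)}},\frac{z_2}{\sqrt{TD(T)}},\frac{z_3}{\sqrt T}\Big).$$

\subsection{Superdiffusive behaviour}

\begin{thm}\label{th1}
The following assertions hold.
\begin{itemize}
\item[(i)] For $j=1,2$, we have $\EE[(Z^j_t)^2]\sim tD(t)$ as $t\to\infty$. Moreover, as $\lambda\to0$,
$$\lambda^2\int_0^\infty e^{-\lambda t}\,\EE[(Z_t^j)^2]\,dt=D(1/\lambda)+O\big(|\log\lambda|^{7/12}\big).$$
\item[(ii)] Let $B^T:=(\Lambda_TZ_{sT})_{s\in[0,1]}$, and let $B$ be a standard Brownian motion in $\RR^3$. For every bounded continuous function $F$ on the Skorohod space,
$$\lim_{T\to\infty}E^\xi[F(B^T)]=\EE[F(B)]\quad\text{in }L^2(\PP).$$
\end{itemize}
\end{thm}

\noindent{\bf Remarks:} 1- Since $\EE[(Z^3_t)^2]=t$, assertion (i) gives $\EE[|Z_t|^2]\sim2tD(t)$. This proves the prediction of \cite{LTV}, pointwise in time and with an exact constant.\\
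2- Assertion (ii) contains the annealed invariance principle. We do not prove convergence for almost every $\xi$.

\subsection{Renewal theorem for the lines}

\begin{thm}\label{th2}
As $t\to\infty$,
$$\int_0^t\PP(Z_s\in\ell_1)\,ds\sim\tfrac12D(t).$$
As $z=(0,z_2,z_3)\in\ZZ^3$ goes to infinity, uniformly in $0<\lambda\le|z|^{-2}$,
$$\int_0^\infty e^{-\lambda t}\big\{\PP(Z_t\in\ell_1)-\PP(Z_t\in\ell_1+z)\big\}\,dt\sim\tfrac12D(|z|^2).$$
\end{thm}

\noindent{\bf Remark:} Let $V_t:=\sum_{\ell\in\cL_1}(\int_0^t{\bf 1}_{\{Z_s\in\ell\}}\,ds)^2$ be the self-intersection local time of $(Z^2,Z^3)$. The increments of $Z$ are stationary under $\PP$, so Theorems \ref{th1} and \ref{th2} give $\EE[(Z^1_t)^2]\sim\EE[V_t]$. The variance formula for an independent scenery thus survives the feedback.

\subsection{Renewal theorem for the walk (transient case)}

\begin{thm}\label{th3}
For every continuous function $\varphi$ with compact support in $\RR^3$,
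$$\lim_{T\to\infty}\frac1T\int_0^\infty\EE[\varphi(\Lambda_TZ_t)]\,dt=\int_{\RR^3}\frac{\varphi(x)}{2\pi|x|}\,dx.$$
\end{thm}

\subsection{Preliminaries to the proofs}\label{prelim}

We begin with a heuristic, which the proofs do not use. If $N_t$ were independent of $\xi$ in \eqref{rwrs}, the argument of \cite{GP} would replace $e^{iaZ^1_t}$ by $e^{-a^2V_t/2}$. If $Z^2_s$ is Gaussian with variance $sD(s)$, then $V_t$ is close to $2t\int_1^t(2\pi s\sqrt{D(s)})^{-1}ds$. By symmetry this should be $tD(t)$. Hence $tD'(t)=1/(\pi\sqrt{D(t)})$, which is the equation satisfied by our function $D$. Below, Lemma \ref{integrals} resembles the evaluation of the self-intersection term, Lemma \ref{pairing} resembles the average over the scenery, and Lemma \ref{cascade} controls the feedback.

Our tools come from the resolvent method. The decomposition by degree, the splitting into diagonal and off-diagonal terms and the removal of repeated indices are from \cite{LQSY,Yau}; see \cite{LTV,Ng} for oriented lattices. The idea of building an approximate solution degree by degree from a scale-dependent diffusivity is from \cite{CGT,CMT}. Two facts make it work for the present non-Gaussian model. All the errors involve only gradients in the oriented directions, and the free direction forces these gradients to be small.

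Let $H$ be the complex $L^2$ space of the law of $\xi$, with scalar product linear in the second variable. The products $\xi_B:=\prod_{\ell\in B}\xi_\ell$, for finite $B\subset\cL$, form an orthonormal basis. Let $H_n$ be the closed span of those with $\#B=n$. Let $F_n$ be the space of symmetric square summable functions on $\cL^n$, with $\|f\|^2:=\frac1{n!}\sum|f|^2$. We identify $H_n$ with the subspace of functions which vanish when two arguments coincide, and we call $\Pi$ the orthogonal projection on it.

Fix $k\in\TT^3$, the torus being represented by $[-\pi,\pi]^3$. Set $(\theta_z\xi)_\ell:=\xi_{\ell+z}$ and $U_zf:=e^{ik\cdot z}f\circ\theta_z$. Endow $\TT_j:=\{q\in\TT^3:q_j=0\}$ with its Haar probability measure, and let $Q$ be the disjoint union of $\TT_1$ and $\TT_2$. For $q\in\TT_j$, put $\chi_q(\ell):=e^{iq\cdot z}$ if $z\in\ell\in\cL_j$, and $\chi_q(\ell):=0$ if $\ell\notin\cL_j$. The Fourier transform of $f\in F_n$ is
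$$\hat f(q^1,\dots,q^n):=\sum_{\ell^1,\dots,\ell^n}f(\ell^1,\dots,\ell^n)\prod_{l=1}^n\chi_{q^l}(\ell^l).$$
Then $\|f\|^2=\frac1{n!}\int_{Q^n}|\hat f|^2$, and $U_z$ acts as multiplication by $e^{ip\cdot z}$, where
$$p:=k+q^1+\dots+q^n\in\TT^3$$
is the total frequency. Every bounded Borel function $m(p)$ defines in this way an operator $m$. It is a function of the translations, so it commutes with $\Pi$. We set
$$S(p):=\sum_{j=1}^3(1-\cos p_j),\qquad h(p):=p_1^2+p_2^2,\qquad\partial_j:=i\sin p_j,$$
$$[f]^2:=\ip{f}{hf},\qquad\|f\|_+^2:=\ip{f}{(\lambda+S)f}.$$
We write $x\lesssim y$ for $x\le Cy$, where $C$ does not depend on $\lambda$, $k$, $n$, the time or the functions involved. For example, $h(p)\le|p|^2\lesssim S(p)$.

The operators $P^k_tf:=E^\xi[e^{ik\cdot Z_t}f(\theta_{Z_t}\xi)]$ form a semigroup with bounded generator $L=-S+\xi_{\ell_1}\partial_1+\xi_{\ell_2}\partial_2$. Define $b_j\xi_B:={\bf 1}_{\{\ell_j\notin B\}}\xi_{B\cup\{\ell_j\}}$. Multiplication by $\xi_{\ell_j}$ is $b_j+b_j^*$, and $\Pi_j:=b_jb_j^*$ is the projection on the sets containing $\ell_j$. Since $\ell_j+e_j=\ell_j$, these operators commute with every function of $p_j$. Therefore
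\begin{equation}\label{gen}
L=-S+A-A^*,\qquad\text{with }A:=b_1\partial_1+b_2\partial_2:H_n\to H_{n+1}.
\end{equation}
In particular $\mathrm{Re}\ip{f}{(\lambda-L)f}=\|f\|_+^2$, and $P_t^k$ is a contraction. With $R:=(\lambda-L)^{-1}$, we have $\psi_\lambda(k)=\ip{1}{R1}$. This number is real, because $Z$ and $-Z$ have the same annealed law. Finally $L^*1=0$ when $k=0$. So $\Xi_t:=\theta_{Z_t}\xi$ is stationary under $\PP$, and $Z$ has stationary increments.

In Section 2 we determine the singularity of $\psi_\lambda$. Theorem \ref{th1} is deduced in Section 3, and Theorems \ref{th2} and \ref{th3} in Section 4.

\section{Study of the function $\psi_\lambda$}

For $K\ge2$, $\lambda\in(0,1]$ and $\varepsilon>0$, we define
$$g(\varepsilon):=\Big(K^{3/2}+\frac3{2\pi}\log_+\frac1\varepsilon\Big)^{2/3},$$
$$\Sigma(p):=\frac12\sum_{j=1,2}p_j^2\,g(\lambda+p_j^2),\qquad
\Phi(p):=\sum_{j=1,2}p_j^2\,g(\lambda+p_j^2)^{3/4},$$
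$$\Theta:=S+\Sigma,\qquad\Gamma:=(\lambda+\Theta)^{-1}.$$
We will use the elementary bounds
\begin{equation}\label{elem}
0\le g(\varepsilon)-g(\varepsilon')\le\frac1\pi\log\frac{\varepsilon'}\varepsilon\quad(\varepsilon\le\varepsilon'),\qquad
K^{3/4}h\le\Phi\le2K^{-1/4}\Sigma.
\end{equation}
If $K$ is replaced by $K'\ge K$, then $g$ increases by at most $K'-K$, and by a factor at most $K'/K$.

\begin{prop}\label{main}
There exists $K\ge2$ such that, for all $\lambda\in(0,1]$, $k\in\TT^3$ and $t\ge0$, we have $0<\psi_\lambda(k)\le(\lambda+S(k))^{-1}$ and
\begin{gather}
\Big|\sqrt{1/\psi_\lambda(k)-\lambda}-\sqrt{\Theta(k)}\Big|\lesssim\sqrt{\Phi(k)},\label{main1}\\
|\psi_\lambda(k)-\Gamma(k)|\lesssim\Gamma(k)\,g(\lambda+|k|^2)^{-1/8},\label{main2}\\
\big\|P^k_t1-e^{-t\Theta(k)}\big\|\lesssim\big(1+t\lambda+t\Theta(k)\big)\sqrt{\Phi(k)/\lambda}.\label{main3}
\end{gather}
\end{prop}

In particular, as $(\lambda,k)\to(0,0)$,
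$$\frac1{\psi_\lambda(k)}\sim\lambda+\frac{k_3^2}2+\frac12\sum_{j=1,2}k_j^2\,D\Big(\frac1{\lambda+k_j^2}\Big).$$

The proof relies on three lemmas. In the first two, the constants do not depend on $K$. For a function $m$ on $\TT^3$ which is symmetric in $(p_1,p_2)$, we set
$$\overline m(a):=\frac1{(2\pi)^2}\int_{[-\pi,\pi]^2}m(a,u,w)\,du\,dw,\qquad
m^\sharp(p):=\sum_{j=1,2}\sin^2(p_j)\,\overline m(p_j).$$

\begin{lem}\label{integrals}
Let $a\in[-\pi,\pi]$ and $G:=g(\lambda+a^2)$. Then
$$\overline\Gamma(a)=\frac{G-K}2+O(\log G),\qquad
\overline{\Gamma^2\Phi}(a)\le\frac23G^{3/4}+O(\log G),\qquad
\overline{\lambda\Gamma^2}(a)\lesssim1.$$
\end{lem}

\begin{proof}
The last bound follows from $\Gamma\lesssim(\lambda+|p|^2)^{-1}$. Set $\varepsilon:=\lambda+a^2$ and $\mu=\mu(u):=\lambda+\Theta(a,u,0)$. Integrating in $w$, we get
$$\overline\Gamma(a)=\frac1\pi\int_0^\pi\frac{du}{\sqrt{\mu(\mu+2)}},\qquad
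\overline{\Gamma^2\Phi}(a)=\frac1\pi\int_0^\pi\frac{(\mu+1)\,\Phi(a,u,0)}{(\mu(\mu+2))^{3/2}}\,du.$$
Let $I:=\{u:G\sqrt\varepsilon\le u\le1/G\}$. Since $\varepsilon+u^2\lesssim\mu$ and $\Gamma^2\Phi\le2\Gamma$, the complement of $I$ contributes $O(\log G)$ to both integrals. If $I$ is empty, then $G-K\le\log_+(1/\varepsilon)\le4\log G$ and the proof is complete.

Otherwise, for $u\in I$, put $y:=g(u^2)\in[K,G]$. From $\varepsilon\le u^2/G^2$ and \eqref{elem}, we obtain
$$2\mu=(y+O(1))u^2,\qquad yu^2\lesssim\mu\lesssim1/G,\qquad\Phi(a,u,0)=(y^{3/4}+O(1))u^2.$$
The two integrands are therefore $(y^{-1/2}+O(y^{-3/2}))/u$ and $(y^{-3/4}+O(y^{-3/2}))/u$. By the definition of $g$, we have $du/(\pi u)=-\frac12y^{1/2}\,dy$. So the contributions of $I$ are
$$\frac12\int\big(1+O(1/y)\big)\,dy\qquad\text{and}\qquad\frac12\int\big(y^{-1/4}+O(1/y)\big)\,dy.$$
Both are taken over a subinterval of $[K,G]$ whose endpoints are within $O(\log G)$ of $K$ and $G$. The lemma follows.
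\end{proof}

The operator $A^*mA$ records two encounters with the scenery. The next lemma says that its main part comes from two visits to the same line.

\begin{lem}\label{pairing}
Let $m$ be bounded and symmetric in $(p_1,p_2)$, with $0\le m(p)\le M/|p|^2$. For all $n\ge0$ and $f,f'\in H_n$,
$$\big|\ip{Af'}{mAf}-\ip{f'}{m^\sharp f}\big|\lesssim M(n+1)^2\,[f]\,[f'].$$
\end{lem}

\begin{proof}
We may take $M=1$. We will use the bounds
\begin{equation}\label{three}
\int m(p)\,dp_3\lesssim h(p)^{-1/2},\qquad\overline m(a)\lesssim\log\frac{2\pi}{|a|},\qquad\int_{\TT_j}\frac{dq}{h(p+q)}\lesssim\frac1{|p_j|}.
\end{equation}
Define $c_j:F_n\to F_{n+1}$ by
$$(c_jf)(\ell^1,\dots,\ell^{n+1}):=\sum_{l=1}^{n+1}{\bf 1}_{\{\ell^l=\ell_j\}}f\big((\ell^{l'})_{l'\ne l}\big).$$
Then
\begin{equation}\label{chat}
\widehat{c_jf}(q^1,\dots,q^{n+1})=\sum_{l=1}^{n+1}{\bf 1}_{\{q^l\in\TT_j\}}\hat f\big((q^{l'})_{l'\ne l}\big).
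\end{equation}
Note that removing an entry which lies in $\TT_j$ does not change $p_j$. On $H_n$, we have $\Pi c_j=b_j$ and $(1-\Pi)c_j=c_j\Pi_j$. Set $A^\circ:=\sum_jc_j\partial_j$ and $J:=\sum_jc_j\Pi_j\partial_j$. Since $\Pi$ commutes with $m$,
\begin{equation}\label{split}
\ip{Af'}{mAf}=\ip{A^\circ f'}{mA^\circ f}-\ip{Jf'}{mJf}.
\end{equation}

\underline{We start with the first term of \eqref{split}}. By \eqref{chat}, it is a sum over pairs of removed entries. The $n+1$ terms in which the same entry is removed on both sides add up to $\ip{f'}{m^\sharp f}$. The other $n(n+1)$ terms are equal by symmetry. The modulus of their sum is at most $\frac n{n!}\sum_{j,j'}\int_{Q^{n-1}}I_{j,j'}(\bq)\,d\bq$, where
$$I_{j,j'}(\bq):=\int_{\TT_j}\int_{\TT_{j'}}m(p)\,|p_j|\,|p_{j'}|\,|\hat f(y',\bq)|\,|\hat f'(y,\bq)|\,dy'\,dy$$
and $p$ is the total frequency of $(y,y',\bq)$. The total frequencies of $(y',\bq)$ and $(y,\bq)$ are $p-y$ and $p-y'$. We claim that
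\begin{equation}\label{claim}
I_{j,j'}(\bq)^2\lesssim\int_{\TT_{j'}}h(p-y)\,|\hat f(y',\bq)|^2\,dy'\ \int_{\TT_j}h(p-y')\,|\hat f'(y,\bq)|^2\,dy.
\end{equation}
Given this, the Cauchy--Schwarz inequality in $\bq$ bounds the sum by $Cn[f][f']$.

To prove \eqref{claim}, fix $\bq$. The function $m(p)$ depends on $y_3$ and $y'_3$ only through their sum, and $h$ does not depend on them. We apply Young's inequality in these two variables, with the first bound of \eqref{three}. This replaces $m(p)$ by $Ch(p)^{-1/2}$. It also replaces $|\hat f|$ and $|\hat f'|$ by their $L^2$ norms in $y_3'$ and $y_3$. These norms are functions of one variable each, which we call $F$ and $F'$.

If $j\ne j'$, then $F$ is a function of $p_j$ and $F'$ is a function of $p_{j'}$. Hence
$$I_{j,j'}(\bq)\lesssim\iint\frac{|p_j|F(p_j)\ |p_{j'}|F'(p_{j'})}{|p_j|+|p_{j'}|}\,dp_j\,dp_{j'}.$$
By Hilbert's inequality, the kernel $(|u|+|u'|)^{-1}$ is bounded on $L^2(\RR)$. Since $p_j^2\le h(p-y)$ and $p_{j'}^2\le h(p-y')$, we get \eqref{claim}.

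If $j=j'$, then $p_j$ does not depend on $y$ or $y'$, and $p_j^2h(p)^{-1/2}\le|p_j|$. Hence $I_{j,j}(\bq)\lesssim|p_j|\int F\int F'$. The Cauchy--Schwarz inequality and the last bound of \eqref{three} give \eqref{claim}.

\underline{We turn to the second term of \eqref{split}}, which vanishes if $n=0$. The Cauchy--Schwarz inequality in \eqref{chat} gives $\ip{c_j\phi}{mc_j\phi}\le(n+1)\ip{\phi}{\overline m(p_j)\phi}$ for $\phi\in F_n$. As $\Pi_j$ commutes with functions of $p_j$, we obtain
$$\ip{Jf}{mJf}\le2(n+1)\sum_j\big\|\Pi_j\,\overline m(p_j)^{1/2}\partial_jf\big\|^2.$$
By Parseval's identity and then \eqref{three}, each term of this sum is at most
\begin{align*}
\frac1{(n-1)!}\int_{Q^{n-1}}p_j^2\,\overline m(p_j)\Big|\int_{\TT_j}\hat f(y,\bq)\,dy\Big|^2d\bq
&\lesssim\frac1{(n-1)!}\int_{Q^{n-1}}|p_j|\,\overline m(p_j)\int_{\TT_j}h\,|\hat f(y,\bq)|^2\,dy\,d\bq\\
&\lesssim n[f]^2.
\end{align*}
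The same holds for $f'$. Since $m\ge0$, we conclude that $|\ip{Jf'}{mJf}|\lesssim(n+1)^2[f][f']$.
\end{proof}

The error in Lemma \ref{pairing} grows with the degree, so we let $K$ grow with the degree too. Set $K_n:=(n+n_0)^3$, where $n_0\ge2$ is an integer. We write $g_n,\Sigma_n,\Phi_n,\Gamma_n$ for the functions defined with $K=K_n$. From now on, the symbols without index refer to $K=K_0$.

\begin{lem}\label{cascade}
One can choose $n_0$ so that the following holds. Let $\lambda\in(0,1]$ and $f\in H_d$. Assume either that $d=0$, or that $d=1$ and $k=0$. Define
$$v_d:=\Gamma_df,\qquad v_{n+1}:=\Gamma_{n+1}Av_n\quad(n\ge d),\qquad\beta:=\ip{v_d}{\Phi_dv_d}.$$
Then $v:=\sum_{n\ge d}v_n$ converges in $H$, and $(\lambda-L)v=f+r$, where $r=\sum_{n\ge d}r_n$ and $r_n\in H_n$. Moreover, for all $n\ge d$ and $u\in H_n$,
\begin{gather}
\lambda\|v_{n+1}\|^2\lesssim(4/5)^n\beta,\label{c1}\\
|\ip{u}{r_n}|^2\lesssim(4/5)^n\beta\,[u]^2,\label{c2}\\
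\|v_{n+1}\|_+^2\lesssim(4/5)^n\,g(\lambda)^{1/4}\beta.\label{c3}
\end{gather}
\end{lem}

\begin{proof}
Let $\beta_n:=\ip{v_n}{\Phi_nv_n}$, so that $[v_n]^2\le K_n^{-3/4}\beta_n$. We first show that
\begin{equation}\label{contr}
\beta_{n+1}\le\tfrac34\beta_n.
\end{equation}
We have $\beta_{n+1}=\ip{Av_n}{mAv_n}$ with $m:=\Gamma_{n+1}^2\Phi_{n+1}$. By \eqref{elem}, $m(p)\lesssim K_n^{-1/4}|p|^{-2}$. Recall that $K_0\le g_{n+1}\le(K_{n+1}/K_n)g_n$. So, if $n_0$ is large, Lemma \ref{integrals} gives $m^\sharp\le\frac7{10}\Phi_n$ for every $n$. By Lemma \ref{pairing},
$$\beta_{n+1}\le\Big(\frac7{10}+\frac{C(n+1)^2}{K_n}\Big)\beta_n\le\Big(\frac7{10}+\frac C{n_0}\Big)\beta_n,$$
with an absolute constant $C$. We now fix $n_0$ so large that \eqref{contr} holds. Then $K_n^2\beta_n\lesssim(4/5)^n\beta$.

Lemmas \ref{integrals} and \ref{pairing}, applied to $m=\lambda\Gamma_{n+1}^2$, give $\lambda\|v_{n+1}\|^2\lesssim(n+1)^2[v_n]^2$. This proves \eqref{c1} and the convergence of the series.

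Next we compute $(\lambda-L)v$ from \eqref{gen}. If $d=1$, its component in $H_0$ is $A^*v_1$, which vanishes because $A1=0$ when $k=0$. For $n\ge d$, we use $\lambda+S=\Gamma_n^{-1}-\Sigma_n$. The component in $H_n$ is then $f{\bf 1}_{\{n=d\}}+r_n$, with
$$r_n:=(A^*\Gamma_{n+1}A-\Sigma_n)v_n.$$
We have $0\le g_{n+1}-g_n\le K_{n+1}\lesssim K_n$. By \eqref{elem}, we also have $(a^2-\sin^2a)\,g_n(\lambda+a^2)\lesssim K_na^2$ on $[-\pi,\pi]$. Thus Lemma \ref{integrals} gives
$$|\Gamma_{n+1}^\sharp-\Sigma_n|\lesssim\sum_{j=1,2}p_j^2\big(K_n+\log g_n(\lambda+p_j^2)\big)\lesssim K_n\sqrt{h\,\Phi_n}.$$
Together with Lemma \ref{pairing} for $m=\Gamma_{n+1}$, this yields
$$|\ip{u}{r_n}|\lesssim K_n\,[u]\sqrt{\beta_n}+(n+1)^2[u][v_n]\lesssim K_n\,[u]\sqrt{\beta_n},$$
and \eqref{c2} follows. Finally,
$$\|v_{n+1}\|_+^2\le\ip{Av_n}{\Gamma_{n+1}Av_n}=\ip{v_n}{\Sigma_nv_n+r_n}\lesssim\big(g_n(\lambda)^{1/4}+K_n\big)\beta_n,$$
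which gives \eqref{c3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
We take $K=K_0$, and we write $\psi,\Gamma,\Theta,\Phi$ for the values of these functions at $k$. Apply Lemma \ref{cascade} to $f=1$. Then $v_0=\Gamma$, $\beta=\Gamma^2\Phi$ and $v=R1+Rr$. Summing \eqref{c2} over $n$, we get
\begin{equation}\label{rbound}
|\ip{u}{r}|\lesssim\Gamma\sqrt\Phi\,[u]\qquad\text{for all }u\in H.
\end{equation}

Let $u:=R^*1$. Its component in $H_0$ is $\psi$, and $\|u\|_+^2=\mathrm{Re}\ip{u}{1}=\psi$. It follows that $\psi>0$, that $(\lambda+S(k))\psi^2\le\psi$, and that
$$[u]^2\lesssim\ip{u}{Su}=\psi-\lambda\|u\|^2\le\psi-\lambda\psi^2.$$
Now $\Gamma=\ip1v=\psi+\ip ur$, so $|\Gamma-\psi|\lesssim\Gamma\sqrt{\Phi(\psi-\lambda\psi^2)}$. Dividing by $\psi\Gamma$ and setting $x:=1/\psi-\lambda\ge0$, we obtain $|x-\Theta|\lesssim\sqrt{\Phi x}$. This implies \eqref{main1}.

Since $\Phi\le2g(\lambda+|k|^2)^{-1/4}\Theta$, the estimate \eqref{main1} implies \eqref{main2} when $\lambda+|k|^2$ is below some positive constant. Above this constant, $\psi$, $\Gamma$, $1/\Gamma$ and $g(\lambda+|k|^2)$ are all bounded, so \eqref{main2} holds there too.

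It remains to prove \eqref{main3}. From $\|Rr\|_+^2=\mathrm{Re}\ip{Rr}{r}$ and \eqref{rbound}, we get $\|Rr\|_+\lesssim\Gamma\sqrt\Phi$. By \eqref{c1}, $\lambda\|v-\Gamma\|^2\lesssim\Gamma^2\Phi$. Hence $w:=R1/\Gamma$ satisfies $\|w-1\|\lesssim\sqrt{\Phi/\lambda}$. Moreover $(L+\Theta)w=(\lambda+\Theta)(w-1)$. Since $P^k_s$ is a contraction,
$$\|P^k_tw-e^{-t\Theta}w\|=\Big\|\int_0^te^{-(t-s)\Theta}P^k_s(L+\Theta)w\,ds\Big\|\le t(\lambda+\Theta)\|w-1\|.$$
Replacing $w$ by $1$ on the left costs at most $2\|w-1\|$.
\end{proof}

\section{Proof of Theorem \ref{th1}}

\subsection{Study of the Laplace transform}
Let $W(\lambda):=\int_0^\infty e^{-\lambda t}\,\EE[(Z^j_t)^2]\,dt$. The number of jumps before time $t$ is Poisson with mean $3t$, so $\psi_\lambda(ae_j)=\lambda^{-1}-\frac{a^2}2W(\lambda)+o(a^2)$ as $a\to0$. We apply \eqref{main1} at $k=ae_j$, divide by $|a|$ and let $a\to0$. This gives
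$$\Big|\lambda\sqrt{W(\lambda)}-\sqrt{1+g(\lambda)}\Big|\lesssim g(\lambda)^{3/8}.$$
Hence $\lambda^2W(\lambda)=g(\lambda)+O(g(\lambda)^{7/8})$. As $g(\lambda)=D(1/\lambda)+O(1)$, the second part of (i) is proved.

\subsection{Study of the finite-dimensional distributions}
Fix $\zeta\in\RR^3$, and take $\lambda=1/T$ and $k=\Lambda_T\zeta$. As $T\to\infty$, we have $g(\lambda+k_j^2)\sim D(T)$ for $j=1,2$. So
$$T\Theta(k)\to\tfrac12|\zeta|^2\qquad\text{and}\qquad T\Phi(k)=O\big(D(T)^{-1/4}\big).$$
By \eqref{main3}, $P^{\Lambda_T\zeta}_{sT}1$ converges to $e^{-s|\zeta|^2/2}$ in $H$, for every $s\ge0$.

Now let $0=s_0<\dots<s_l\le1$ and $\zeta^1,\dots,\zeta^l\in\RR^3$. By the Markov property,
$$E^\xi\Big[\prod_{n=1}^le^{i\zeta^n\cdot(B^T_{s_n}-B^T_{s_{n-1}})}\Big]=P^{\Lambda_T\zeta^1}_{(s_1-s_0)T}\cdots P^{\Lambda_T\zeta^l}_{(s_l-s_{l-1})T}\,1.$$
Each factor is a contraction of $H$. By induction on $l$, we get
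\begin{equation}\label{fdd}
E^\xi\Big[\prod_{n=1}^le^{i\zeta^n\cdot(B^T_{s_n}-B^T_{s_{n-1}})}\Big]\longrightarrow\prod_{n=1}^le^{-(s_n-s_{n-1})|\zeta^n|^2/2}\quad\text{in }L^2(\PP).
\end{equation}

\subsection{Study of the moments}
The geometric decay in Lemma \ref{cascade} gives access to a moment of order larger than $2$.

\begin{lem}\label{moment}
Let $\nu:=11/5$. For $t\ge1$ and $j=1,2$, we have $\|Z^j_t\|_{L^\nu(\PP)}\lesssim\sqrt{t\,g(1/t)}$.
\end{lem}

\begin{proof}
By symmetry we take $j=1$. Let $k=0$ and $\lambda=1/t$. For $F\in L^\nu$, put
$$\mathcal N(F):=\sqrt\lambda\,\|F\|_\nu+\sum_{l=1}^3\|U_{e_l}F-F\|_\nu.$$
Bonami's inequality \cite{Bon} states that $\|F\|_\nu\le(\nu-1)^{n/2}\|F\|_2$ for $F\in H_n$. Consequently
\begin{equation}\label{hyper}
\mathcal N(F)\lesssim(6/5)^{n/2}\|F\|_+\qquad\text{for }F\in H_n.
\end{equation}
Apply Lemma \ref{cascade} to $f=\xi_{\ell_1}$. For this function $\ip{f}{mf}=\overline m(0)$, so Lemma \ref{integrals} gives $\beta\lesssim g(\lambda)^{3/4}$ and $\|v_1\|_+^2\le\overline{\Gamma_1}(0)\lesssim g(\lambda)$. Set $\phi_n:=(\lambda+S)^{-1}r_n$ and $\phi:=\sum_n\phi_n$. By \eqref{c3}, and by \eqref{c2} with $u=\phi_n$,
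$$\|v_n\|_+^2+\|\phi_n\|_+^2\lesssim(4/5)^ng(\lambda).$$
Since $\frac65\cdot\frac45<1$, we can sum \eqref{hyper} over $n$ and obtain
\begin{equation}\label{Nbound}
\mathcal N(v)+\mathcal N(\phi)\lesssim\sqrt{g(\lambda)}.
\end{equation}

For $F\in L^\nu$, consider the martingale $\cM_t(F):=F(\Xi_t)-F(\Xi_0)-\int_0^tLF(\Xi_s)\,ds$. Its quadratic variation is the sum of the squared jumps of $F(\Xi)$. The jump times form a Poisson process of rate $3$ which is independent of the jump chain, and the jump chain is stationary. So the Burkholder--Davis--Gundy and Minkowski inequalities give
$$\|\cM_t(F)\|_\nu\lesssim\sqrt t\,\mathcal N(F).$$
The reversed process $(\Xi_{t-s})_{s\le t}$ has generator $L^*$, which corresponds to a walk moving against the orientations. Hence the same bound holds for
$$\cM^*_t(F):=F(\Xi_0)-F(\Xi_t)-\int_0^tL^*F(\Xi_s)\,ds.$$
As in \cite{LZ}, we use the identity $\cM_t(F)+\cM_t^*(F)=2\int_0^tSF(\Xi_s)\,ds$. From $f=(\lambda-L)v-(\lambda+S)\phi$, we get
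$$\int_0^tf(\Xi_s)\,ds=\lambda\int_0^t(v-\phi)(\Xi_s)\,ds+v(\Xi_0)-v(\Xi_t)+\cM_t(v)-\frac{\cM_t(\phi)+\cM^*_t(\phi)}2.$$
By stationarity and \eqref{Nbound}, each term on the right has $L^\nu$ norm $O(\sqrt{tg(\lambda)})$. Finally, $Z^1_t-\int_0^tf(\Xi_s)\,ds$ is a martingale with unit jumps occurring at rate $1$. Its $L^\nu$ norm is $O(\sqrt t)$.
\end{proof}

\subsection{End of the proof}
Let $\tilde B^T$ be defined as $B^T$, with $Z$ replaced by its linear interpolation between integer times. We use Lemma \ref{moment}, the bound $\|Z_t^3\|_\nu\lesssim\sqrt t$ for $t\ge1$, and the stationarity of the increments. They give
$$\EE\big[|\tilde B^T_s-\tilde B^T_{s'}|^\nu\big]\lesssim|s-s'|^{\nu/2}\qquad(s,s'\in[0,1],\ T\ge2).$$
As $\nu>2$, Kolmogorov's criterion shows that $(\tilde B^T)_T$ is tight. The number of jumps in a unit time interval is Poisson with mean $3$, so $\sup_s|B^T_s-\tilde B^T_s|\to0$ in probability.

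Following \cite{BS}, we consider two copies of $B^T$ which are independent given $\xi$. Under $\PP$ this pair is tight, with continuous limit points. By \eqref{fdd}, it converges in law to a pair of independent standard Brownian motions. Hence the first two moments of $E^\xi[F(B^T)]$ converge to $\EE[F(B)]$ and $\EE[F(B)]^2$. This proves (ii).

In particular, $Z^j_t/\sqrt{tD(t)}$ converges in law to a standard Gaussian variable. By Lemma \ref{moment} its square is uniformly integrable, and the first part of (i) follows.\qed

\section{Proof of Theorems \ref{th2} and \ref{th3}}

In this section we write $\Gamma^{(\lambda)}$ instead of $\Gamma$, to show the dependence on $\lambda$.

\subsection{Proof of Theorem \ref{th2}}
By Fourier inversion, and since $\psi_\lambda$ is even,
$$\int_0^\infty e^{-\lambda t}\,\PP(Z_t\in\ell_1+z)\,dt=\int_{\TT_1}\psi_\lambda(k)\cos(k\cdot z)\,dk.$$
By \eqref{main2}, for every $\eta>0$ there exists $C_\eta$ such that
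\begin{equation}\label{eta}
|\psi_\lambda(k)-\Gamma^{(\lambda)}(k)|\le\eta\,\Gamma^{(\lambda)}(k)+C_\eta\qquad\text{for all }\lambda\in(0,1],\ k\in\TT^3.
\end{equation}
Lemma \ref{integrals} with $a=0$ gives
\begin{equation}\label{total}
\int_{\TT_1}\Gamma^{(\lambda)}(k)\,dk\sim\tfrac12D(1/\lambda)\qquad\text{as }\lambda\to0.
\end{equation}
By \eqref{eta}, the same holds for $\psi_\lambda$. The function $D$ is slowly varying, so Karamata's Tauberian theorem \cite[Section XIII.5]{Fel} gives the first assertion.

For the second one, let $\rho:=1/|z|$ and $\lambda\le\rho^2$. As $1-\cos\ge0$, by \eqref{eta} and \eqref{total} it is enough to prove that
\begin{equation}\label{pot}
\int_{\TT_1}\Gamma^{(\lambda)}(k)\,(1-\cos(k\cdot z))\,dk=\int_{\TT_1}\Gamma^{(\rho^2)}(k)\,dk+O(1).
\end{equation}
Write $k=(0,u,w)$, and let $\Delta$ be the square $\{|u|\le\rho,\ |w|\le\rho\}$. On $\Delta$ both integrands are $O(\rho^{-2})$, so $\Delta$ contributes $O(1)$ to each side. By \eqref{elem},
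$$\Big|\frac1{\Gamma^{(\lambda)}(k)}-\frac1{\Gamma^{(\rho^2)}(k)}\Big|\lesssim\rho^2+u^2\log\Big(1+\frac{\rho^2}{u^2}\Big)\lesssim\rho^2.$$
Hence $|\Gamma^{(\lambda)}(k)-\Gamma^{(\rho^2)}(k)|\lesssim\rho^2|k|^{-4}$, and the integral of this bound outside $\Delta$ is $O(1)$.

It remains to bound the integral of $\Gamma^{(\lambda)}(k)\cos(k\cdot z)$ outside $\Delta$. The function $\Gamma^{(\lambda)}(0,u,w)$ is even in each variable, so we may replace $\cos(k\cdot z)$ by $\cos(uz_2)\cos(wz_3)$. By \eqref{elem}, it is also nonincreasing in $|u|$ and in $|w|$. Suppose that $|z_2|\ge|z_3|$; in the other case, exchange the roles of $u$ and $w$. For fixed $w$, the variable $|u|$ ranges over $[u_0,\pi]$, with $u_0:=\rho{\bf 1}_{\{|w|\le\rho\}}$. The second mean value theorem gives
$$\Big|\int_{u_0}^\pi\Gamma^{(\lambda)}(0,u,w)\cos(uz_2)\,du\Big|\le\frac{2\,\Gamma^{(\lambda)}(0,u_0,w)}{|z_2|}\lesssim\frac\rho{\rho^2+w^2}.$$
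The integral in $w$ is $O(1)$, which proves \eqref{pot}.\qed

\subsection{Proof of Theorem \ref{th3}}
Let $\mu_T$ be the measure defined by $\mu_T(\varphi):=T^{-1}\int_0^\infty\EE[\varphi(\Lambda_TZ_t)]\,dt$. First take $\varphi(x)=(2\pi)^{-3}\int\hat\varphi(\zeta)e^{i\zeta\cdot x}\,d\zeta$, with $\hat\varphi$ smooth and compactly supported. Then
\begin{equation}\label{inv}
\frac1T\int_0^\infty e^{-\lambda t}\,\EE[\varphi(\Lambda_TZ_t)]\,dt=\frac1{(2\pi)^3}\int_{\RR^3}\hat\varphi(\zeta)\,\frac{\psi_\lambda(\Lambda_T\zeta)}T\,d\zeta.
\end{equation}
Let $T$ be large, $\lambda\le1/T$, and $\zeta$ in the support of $\hat\varphi$. Then $g(\lambda+|\Lambda_T\zeta|^2)\ge cD(T)$, with $c>0$ depending only on $\varphi$. Thus $\Gamma^{(\lambda)}(\Lambda_T\zeta)/T=O(|\zeta|^{-2})$. By \eqref{main2}, replacing $\psi_\lambda$ by $\Gamma^{(\lambda)}$ changes \eqref{inv} by $O(D(T)^{-1/8})$. Moreover, if $\zeta_1\zeta_2\ne0$,
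$$\lim_{T\to\infty}\lim_{\lambda\to0}\frac{\Gamma^{(\lambda)}(\Lambda_T\zeta)}T=\frac2{|\zeta|^2},$$
which is the Fourier transform of $(2\pi|x|)^{-1}$. By dominated convergence,
\begin{equation}\label{band}
\lim_{T\to\infty}\mu_T(\varphi)=\int_{\RR^3}\frac{\varphi(x)}{2\pi|x|}\,dx,
\end{equation}
provided that the left side of \eqref{inv} tends to $\mu_T(\varphi)$ as $\lambda\to0$.

We conclude with a classical device from renewal theory (see \cite{Bre}). Choose $\varphi_0$ in the above class with $\varphi_0>0$ everywhere, for instance by convolving a nonnegative nonzero element of the class with a Gaussian density. By monotone convergence, \eqref{band} holds for $\varphi_0$, and $\mu_T(\varphi_0)$ is finite for large $T$. By dominated convergence, \eqref{band} then holds for $\varphi_0(x)e^{iy\cdot x}$, for every $y\in\RR^3$. L\'evy's continuity theorem shows that the finite measures $\varphi_0\,\mu_T$ converge weakly to $\varphi_0(x)(2\pi|x|)^{-1}dx$. If $\varphi$ is continuous with compact support, it suffices to integrate $\varphi/\varphi_0$ against them.\qed

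\medskip
\noindent{\bf Remark:} The free direction is essential in \eqref{contr}. At each degree it absorbs half of the energy, and this is why the constant $2/3$ in Lemma \ref{integrals} is smaller than $1$. If the third direction is oriented too, the corresponding computation gives $4/3$. So the argument does not apply to the Manhattan lattice of \cite{Ng}.

\end{document}
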